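\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\setlist[enumerate]{label=\upshape(\roman*)}

\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Ramsey numbers of tight cycles and $\ell$-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the two-colour Ramsey number of the $k$-uniform $\ell$-cycle on $n$ vertices asymptotically for all $1\le\ell<k$. For tight cycles it equals $\big(1+\frac{1}{\gcd(k,n)}+o(1)\big)n$, as conjectured by Haxell, \L uczak, Peng, R\"odl, Ruci\'nski, and Skokan. For $\ell\le k-2$ it equals $\big(1+\frac{1}{\lceil k/(k-\ell)\rceil(k-\ell)}+o(1)\big)n$. The conjecture was previously known for $k\le3$ and, by a theorem of Pfenninger, for $n$ divisible by $k$.
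\end{abstract}

\maketitle

\section{Introduction}

Let $1\le\ell<k$ and let $n\ge 2k$ be a multiple of $k-\ell$. The \emph{$\ell$-cycle} $C_n^{k,\ell}$ is the $k$-uniform hypergraph on $\mathbb Z/n\mathbb Z$ whose edges are the intervals $\{j(k-\ell)+1,\dots,j(k-\ell)+k\}$ with $j\in\mathbb Z$. It is called \emph{loose} if $\ell=1$ and \emph{tight} if $\ell=k-1$. The \emph{Ramsey number} $R(F)$ of a $k$-uniform hypergraph $F$ is the least $N$ such that every red--blue colouring of the $k$-subsets of an $N$-set contains a monochromatic copy of $F$.

The Ramsey numbers of graph cycles were found by Rosta~\cite{Ro} and by Faudree and Schelp~\cite{FS}. They are about $3n/2$ for even $n$ and about $2n$ for odd $n$. For hypergraphs, Haxell et al.~\cite{H1} proved $R(C_n^{3,1})=(5/4+o(1))n$, and the exact value is due to Omidi and Shahsiah~\cite{OS}. Gy\'arf\'as, S\'ark\"ozy, and Szemer\'edi~\cite{GSS} extended the asymptotic result to loose cycles of every uniformity.

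\begin{theorem}\label{thm:loose}
For every $k\ge3$ we have $R(C_n^{k,1})=\big(1+\frac1{2(k-1)}+o(1)\big)n$.\qed
\end{theorem}

The lower bound comes from a colouring that makes sense for every $\ell$. Put
\[
\tau=\frac{1}{\lceil k/(k-\ell)\rceil\,(k-\ell)}
\]
and take disjoint sets $X$ and $Y$ with $|X|=\lceil\tau n\rceil-1$ and $|Y|=n-1$. Colour the $k$-sets meeting $X$ red and all others blue. There is no room for a blue $C_n^{k,\ell}$. The cycle has $n/(k-\ell)$ edges and maximum degree $\lceil k/(k-\ell)\rceil$, so a red copy would need $\tau n$ vertices in $X$. Hence $R(C_n^{k,\ell})\ge(1+\tau)n-1$.

For tight cycles the residue of $n$ modulo $k$ matters. Let $d=\gcd(k,n)$, take $|X|=n/d-1$ and $|Y|=n-1$, and colour each $k$-set $e$ by the parity of $|e\cap X|$. Along a monochromatic tight cycle $|e\cap X|$ is constant. On a cycle with $n$ vertices, membership in $X$ therefore has the periods $k$ and $n$, and so it has period $d$. Such a cycle lies in $Y$ or has at least $n/d$ vertices in $X$, and neither is possible. Hence $R(C_n^{k,k-1})\ge(1+1/d)n-1$. Haxell, \L uczak, Peng, R\"odl, Ruci\'nski, and Skokan~\cite{H2} proved that this bound is asymptotically sharp for $k=3$ and conjectured the same for every $k$ (see also~\cite{LP,Pf}).

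\begin{conjecture}\label{conj}
For every $k\ge2$ we have $R(C_n^{k,k-1})=\big(1+\frac1{\gcd(k,n)}+o(1)\big)n$.
\end{conjecture}

Lo and Pfenninger~\cite{LP} confirmed this for $k=4$ and $4\mid n$. Pfenninger~\cite{Pf} then settled the divisible case in all uniformities.

\begin{theorem}\label{thm:Pf}
If $k\ge3$ and $k\mid n$, then $R(C_n^{k,k-1})=\big(1+\frac1k+o(1)\big)n$.\qed
\end{theorem}

As far as we know, no case of Conjecture~\ref{conj} with $k\ge4$ and $k\nmid n$ has been established. For $2\le\ell\le k-2$ we know of no asymptotically sharp result beyond those implied by Theorem~\ref{thm:Pf}. We prove the conjecture and treat all other values of $\ell$ at the same time.

\begin{theorem}[Main result]\label{thm:main}
Let $1\le\ell<k$. As $n\to\infty$ through the multiples of $k-\ell$,
\[
R(C_n^{k,\ell})=(1+\lambda+o(1))n,\qquad\text{where}\quad
\lambda=\begin{cases}1/\gcd(k,n)&\text{if }\ell=k-1,\\ \tau&\text{if }\ell\le k-2.\end{cases}
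\]
\end{theorem}

In particular, tight cycles are the only $\ell$-cycles for which the residue of $n$ affects the leading term. In view of the two colourings above, Theorem~\ref{thm:main} reduces to the following upper bound.

\begin{theorem}\label{thm:upper}
For all $1\le\ell<k$ and $0<\gamma\le1$ there is an $n_0$ such that for every $n\ge n_0$ divisible by $k-\ell$, every red--blue colouring of the $k$-subsets of a set of $\lceil(1+\lambda+\gamma)n\rceil$ vertices contains a monochromatic $C_n^{k,\ell}$.
\end{theorem}

The proof does not use Theorems~\ref{thm:loose} and~\ref{thm:Pf}, and it needs only the weak form of the hypergraph regularity lemma.

\section{Main lemmas}

\subsection{Outline of the proof of Theorem~\ref{thm:upper}}

We adapt the strategy of Bastos, Mota, Schacht, Schnitzer, and Schulenburg~\cite{BMSSS}, who studied Hamiltonian $\ell$-cycles under a minimum degree condition. They tile a weak reduced hypergraph fractionally by homomorphic images that load the vertices of an edge unequally. The tiling is turned into boundedly many $\ell$-paths, and these are joined through a reservoir. Our Path-Tiling Lemma (Lemma~\ref{lem:tiling}) uses such tilings for every $\ell$. It describes the obstruction to a large tiling by a vertex weighting, which we obtain from linear programming duality.

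In the Ramsey problem no degree condition guarantees that the paths can be joined. As in \L uczak's method of connected matchings~\cite{Lu}, we need a large tiling inside one monochromatic component. That component must also contain a closed walk whose length has the right residue.

We first solve this problem for \emph{patterns}, which describe colourings in which every vertex has many twins. The monochromatic components of a pattern form a tree (Lemma~\ref{lem:tree}), and orienting this tree yields a component with a large tiling (Lemma~\ref{lem:centre}). The main new ingredient is the Wall Lemma (Lemma~\ref{lem:wall}). It says that an inner node of the tree either allows us to reorder the vertices of an edge arbitrarily, or consists of all edges with a given number of vertices in a fixed set. The second alternative is what happens in the parity colouring. This leads to the Pattern Lemma (Lemma~\ref{lem:pattern}).

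The Connecting Lemma (Lemma~\ref{lem:connecting}) transfers the result to arbitrary colourings by random sampling. The Reservoir Lemma (Lemma~\ref{lem:reservoir}) then sets aside the vertices used to join the paths.

Several ideas have precedents. Lemma~\ref{lem:tree} is a form of the planar connectivity argument in~\cite{Pf}. Sankar~\cite{Sa} described closed tight walks by permutation groups. Sampling bounded subhypergraphs and blowing them up is a technique of Lang~\cite{La} and of Lang and Sanhueza-Matamala~\cite{LS}. The unbalanced $\ell$-paths and Fact~\ref{fact:walks}\ref{it:perm} go back to K\"uhn, Mycroft, and Osthus~\cite{KMO}.

\smallskip
We now fix $k$ and $\ell$ and write
\[
s=k-\ell,\qquad q=\lceil k/s\rceil,\qquad \tau=\frac1{qs},\qquad\sigma=\frac{1-\tau}{k-1},\qquad P=k!\,.
\]
Note that $\tau\le1/k\le\sigma$, with equality if $s\mid k$. We also fix $r\in\{0,\dots,P-1\}$, which will be the residue of $n/s$ modulo $P$. Accordingly, $\lambda=1/\gcd(k,r)$ if $s=1$, and $\lambda=\tau$ otherwise. In both cases $\lambda\ge\tau$.

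A sequence $z_1,\dots,z_{k+ts}$ has $t$ \emph{steps}, and its \emph{windows} are the tuples $(z_{js+1},\dots,z_{js+k})$ with $0\le j\le t$. It leads \emph{from} its first window \emph{to} its last one, and the terms outside these two windows are \emph{inner}. An \emph{$\ell$-path} is such a sequence of distinct vertices, and its edges are its windows. A tuple is \emph{injective} if its entries are distinct.

A \emph{weighting} of a finite set is a map $w$ from that set to $[0,1/\tau]$, and $\overline w$ denotes its mean. For a $k$-set or an injective $k$-tuple $e$ put
\[
\|e\|_w=\min_{v\in e}\Big(\tau w(v)+\sigma\sum_{u\in e\setminus\{v\}}w(u)\Big).
\]
We say that $w$ \emph{covers} $e$ if $\|e\|_w\ge1$. The quantity $\|e\|_w$ is non-decreasing in each weight, and the minimum is attained at a heaviest vertex of $e$. If $s\mid k$, it is the mean of $w$ on $e$. Every $e$ containing a vertex of weight $1/\tau$ is covered.

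\subsection{Patterns}

A \emph{pattern} on $[m]$ is a red--blue colouring of the $k$-element multisets with elements in $[m]$. We write multisets additively. A tuple $x\in[m]^k$ is an \emph{ordering} of $x_1+\dots+x_k$. It inherits the colour of this multiset and is said to lie in every family containing the multiset. We write $x[i\to z]$ for the tuple obtained by replacing $x_i$ with $z$.

Two distinct $k$-multisets are \emph{adjacent} if they have $k-1$ elements in common. A \emph{component} is a maximal connected family of multisets of the same colour. Let $\cT$ be the graph on the components in which two of them are joined if they contain adjacent multisets.

\begin{lemma}\label{lem:tree}
The graph $\cT$ is a tree.
\end{lemma}

\begin{proof}
Clearly $\cT$ is connected. Fix an edge $\cC\cC'$ of $\cT$. For equal or adjacent multisets $e$ and $f$, let $\theta(e,f)\in\mathbb Z/2\mathbb Z$ be $1$ if one of them lies in $\cC$ and the other in $\cC'$, and $0$ otherwise. Among three multisets that are pairwise equal or adjacent, two have the same colour and hence the same component. So $\theta$ sums to zero around every such triangle.

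Given $e$, replace its elements one at a time by the element $1\in[m]$, and let $g(e)$ be the sum of $\theta$ along this route. The order of the replacements is irrelevant. Indeed, interchanging two consecutive replacements changes the route by a quadrilateral $f+a+b$, $f+1+b$, $f+1+1$, $f+a+1$. This splits into two triangles, since $f+1+b$ and $f+a+1$ are equal or adjacent. For adjacent multisets $f+a$ and $f+b$ we thus obtain
\[
g(f+a)+g(f+b)=\theta(f+a,f+1)+\theta(f+b,f+1)=\theta(f+a,f+b).
\]
Hence $\theta$ sums to zero along every closed walk of multisets. A cycle of $\cT$ through $\cC\cC'$ would give a closed walk with sum $1$.
\end{proof}

Write $x\approx y$ if $x$ can be turned into $y$ by changing one entry at a time without ever changing the colour. Every member of the component of $x$ has an ordering $y\approx x$. Let $\Gamma(x)$ be the group of those permutations of the $k$ positions that take $x$ to a tuple $y\approx x$. Applying the same permutation to two tuples preserves $\approx$. Hence $x\approx y$ implies $\Gamma(x)=\Gamma(y)$, and the groups of tuples in one component are conjugate.

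A component is \emph{flexible} if these groups are the full symmetric group. For example, a component containing a constant tuple is flexible. For $\emptyset\ne X\subsetneq[m]$ and $0\le j\le k$, the \emph{layer} $\Lambda_j=\Lambda_j(X)$ consists of the $k$-multisets with exactly $j$ elements in $X$, counted with multiplicity. Every layer is connected.

\begin{fact}\label{fact:basic}
Every pattern has the following properties.
\begin{enumerate}
\item\label{it:swap} If $i\ne j$ and both $x[i\to z]$ and $x[j\to z]$ have the colour of $x$, then $\Gamma(x)$ contains the transposition $(i\,j)$.
\item\label{it:layer} If $\Lambda_j$ is monochromatic, then its component is flexible, or it equals $\Lambda_j$ and $0<j<k$.
\item\label{it:next} If $\Lambda_j$ is a component and $0<j<k$, then all members of $\Lambda_{j-1}\cup\Lambda_{j+1}$ have the other colour.
\end{enumerate}
\end{fact}

\begin{proof}
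For~\ref{it:swap}, change the entries in positions $i$ and $j$ by
\[
(x_i,x_j)\to(z,x_j)\to(z,x_i)\to(x_j,x_i).
\]
For~\ref{it:layer}, note that for $x$ in $\Lambda_j$ the group $\Gamma(x)$ contains all permutations preserving $I=\{i\colon x_i\in X\}$. This settles $j\in\{0,k\}$. Suppose $0<j<k$ and the component is larger than $\Lambda_j$. Then for some $x$ in $\Lambda_j$ a tuple $x[i\to z]$ of the same colour lies outside $\Lambda_j$. By symmetry let $i\in I$ and $z\notin X$. For $i'\notin I$ the tuple $x[i'\to z]$ lies in $\Lambda_j$, so $(i\,i')\in\Gamma(x)$ by~\ref{it:swap}. Hence $\Gamma(x)$ is the full symmetric group. Part~\ref{it:next} holds because every member of $\Lambda_{j\pm1}$ is adjacent to a member of $\Lambda_j$.
\end{proof}

\begin{lemma}[Wall Lemma]\label{lem:wall}
A component of degree at least two in $\cT$ is flexible or equals a layer $\Lambda_j(X)$ with $0<j<k$.
\end{lemma}

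\begin{proof}
Let $\cC$ be such a component and suppose it is not flexible. By Lemma~\ref{lem:tree}, the multisets outside $\cC$ split into non-empty families $\cA$ and $\cB$ with no adjacency between them. Give a $(k-1)$-multiset the \emph{label} $1$ if it is contained in a member of $\cA$, and the label $2$ otherwise. The \emph{faces} of a $k$-multiset are the $(k-1)$-multisets it contains. Call a $k$-multiset \emph{mixed} if it has faces with both labels.

All faces of members of $\cA$ have label $1$, and all faces of members of $\cB$ have label $2$. So every mixed multiset lies in $\cC$. Mixed multisets exist, because we can pass from a $(k-1)$-multiset with label $1$ to one with label $2$ by exchanging one element at a time. From now on the two labels play symmetric roles.

Let $x$ be a mixed tuple. For $a\in\{1,2\}$ let $I_a(x)\ne\emptyset$ be the set of positions $i$ for which $x-x_i$ has label $a$. For $i\in I_1(x)$, $j\in I_2(x)$, and $z\in[m]$, let $\chi_x(i,j,z)$ be the label of $x-x_i-x_j+z$. This multiset is a face of both $x[i\to z]$ and $x[j\to z]$. These two tuples also have the faces $x-x_i$ and $x-x_j$, respectively. Therefore
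\begin{align}
\chi_x(i,j,z)=2\ &\Longrightarrow\ x[i\to z]\text{ is mixed},\label{eq:w1}\\
x[j\to z]\text{ is not mixed}\ &\Longrightarrow\ \chi_x(i',j,z)=2\text{ for all }i'\in I_1(x).\label{eq:w2}
\end{align}
Write $i\sim j$ if $i=j$ or $(i\,j)\in\Gamma(x)$. This is an equivalence relation on $[k]$. It has at least two classes, as $\cC$ is not flexible.

We claim that its classes are $I_1(x)$ and $I_2(x)$. There are $i\in I_1(x)$ and $j\in I_2(x)$ with $i\not\sim j$. Take $z=x_i$, so that $x[i\to z]=x$. By Fact~\ref{fact:basic}\ref{it:swap}, the tuple $x[j\to z]$ is not in $\cC$, and so it is not mixed. By~\eqref{eq:w2} and~\eqref{eq:w1}, the tuple $x[i'\to z]$ is mixed for every $i'\in I_1(x)$. Another application of Fact~\ref{fact:basic}\ref{it:swap} gives $i'\sim i$. Symmetrically, $j'\sim j$ for all $j'\in I_2(x)$, which proves the claim.

Next, $\chi_x(i,j,z)$ does not depend on $i$ and $j$. Indeed, suppose it equals $2$ for some $i$ and $j$. Then $x[i\to z]$ is mixed by~\eqref{eq:w1}. By the claim and Fact~\ref{fact:basic}\ref{it:swap}, no $x[j'\to z]$ with $j'\in I_2(x)$ is mixed. So~\eqref{eq:w2} gives the value $2$ for all pairs. Let $X(x)$ be the set of those $z$ for which the common value is $2$. By the definitions, $x_i\in X(x)$ for $i\in I_1(x)$ and $x_j\notin X(x)$ for $j\in I_2(x)$.

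Finally, let $i\in I_1(x)$, $z\in X(x)$, and $y=x[i\to z]$. Then $y$ is mixed and $y\approx x$, so $x$ and $y$ define the same relation $\sim$. Since $y-y_i=x-x_i$, we have $i\in I_1(y)$, and the claim applied to $y$ gives $I_1(y)=I_1(x)$. Moreover, $y-y_i-y_j=x-x_i-x_j$ for $j\in I_2(x)$, whence $X(y)=X(x)$. Symmetrically, the same holds for $y=x[j\to z]$ with $j\in I_2(x)$ and $z\notin X(x)$. Changing the entries one by one, we see that $\cC$ contains the whole layer $\Lambda_{|I_1(x)|}(X(x))$. By Fact~\ref{fact:basic}\ref{it:layer}, it equals this layer.
\end{proof}

\subsection{Tiling a pattern}

Given $\eta>0$, call a weighting $w$ of $[m]$ \emph{small} if $\overline w\le\frac1{1+\tau}-\eta$. Let $\cL(w)$ be the family of $k$-subsets of $[m]$ that $w$ does not cover. The last part of the next lemma is a weighted relative of the two-colour case of the Alon--Frankl--Lov\'asz theorem~\cite{AFL}.

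\begin{lemma}\label{lem:light}
Let $\eta>0$, let $m$ be sufficiently large, and let $w$ and $w'$ be small weightings of $[m]$. Then $\cL(w)$ is connected, it contains all $k$-subsets of some $(k+1)$-set, and it meets $\cL(w')$.
\end{lemma}

\begin{proof}
Order the vertices by increasing weight $w$. Exchanging a vertex of $e$ that is not among the first $k$ for a missing one that is does not increase $\|e\|_w$. Hence $\cL(w)$ is connected. Each of the first $k+1$ vertices has weight at most $\overline w\,m/(m-k)<1$, which gives the second assertion.

For the third, round $w$ and $w'$ up to multiples of $\eta/2$ and group the vertices by their pairs of rounded values. The number of groups is bounded in terms of $\eta$ and $\tau$. Discard the groups with fewer than $k$ vertices. As $m$ is large, both rounded functions have mean less than $1/(1+\tau)$ on the remaining vertices.

Move the pair of means in the direction $(-1,-1)$ to the boundary of the convex hull of the remaining value pairs. This yields remaining pairs $p$ and $p'$ and some $\mu\in[0,1]$ with
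\begin{equation}\label{eq:mu}
(1+\tau)\big(\mu p_a+(1-\mu)p'_a\big)<1\qquad\text{for }a=1,2.
\end{equation}
If one of $p,p'$ is at most the other in both coordinates, then any $k$ vertices from its group form a member of $\cL(w)\cap\cL(w')$. So assume $p_1>p_1'$ and $p_2<p_2'$.

Put $D_0=0$ and $D_j=\tau+(j-1)\sigma$ for $j\in[k]$. Then $D_{j+1}+D_{k-j}=1+\tau$ for $0\le j<k$. Consequently, the largest $j\in\{0,\dots,k\}$ with $D_j\le(1+\tau)\mu$ also satisfies $D_{k-j}\le(1+\tau)(1-\mu)$. Let $e$ consist of $j$ vertices from the group of $p$ and $k-j$ vertices from the group of $p'$. By~\eqref{eq:mu},
\[
\|e\|_w\le p_1'+D_j(p_1-p_1')<1\qquad\text{and}\qquad\|e\|_{w'}\le p_2+D_{k-j}(p_2'-p_2)<1.\qedhere
\]
\end{proof}

A component is \emph{heavy} if it meets $\cL(w)$ for every small $w$.

\begin{lemma}\label{lem:centre}
For $\eta>0$ and sufficiently large $m$, every pattern on $[m]$ has a heavy component that is flexible or equals a layer $\Lambda_j(X)$ with $0<j<k$.
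\end{lemma}

\begin{proof}
Suppose not. Then $\cT$ has at least two nodes, and by Lemma~\ref{lem:wall} every heavy component is a leaf. Let every heavy component point to its neighbour in $\cT$. For every other component $\cC$ choose a small $w_\cC$ with $\cL(w_\cC)\cap\cC=\emptyset$. The connected family $\cL(w_\cC)$ lies in a single branch of $\cT-\cC$, and we let $\cC$ point to its neighbour in that branch. A tree has fewer edges than nodes, so some two components $\cC$ and $\cC'$ point to each other.

If neither is heavy, then $\cL(w_\cC)$ and $\cL(w_{\cC'})$ lie on opposite sides of the edge $\cC\cC'$, contrary to Lemma~\ref{lem:light}. If both are heavy, then they are the only components. One of them contains a constant tuple and is flexible, a contradiction. If only $\cC$ is heavy, then $\cL(w_{\cC'})\subseteq\cC$, so $\cC$ contains all $k$-subsets of a $(k+1)$-set. By Fact~\ref{fact:basic}\ref{it:swap} it is flexible, again a contradiction.
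\end{proof}

We now bring in the overlap $\ell$ and the residue $r$. A \emph{walk} in a pattern is a sequence in $[m]$ all of whose windows have the same colour. The \emph{blocks} are the sets of positions $\{js+1,\dots,js+s\}$, taken modulo $k$, for $0\le j<k$. A \emph{move} replaces a tuple by one of the same colour that differs from it only inside one block. Moves generate an equivalence relation on $[m]^k$, and the word \emph{class} will refer to this relation. Every position lies in a block, so tuples with $x\approx y$ belong to the same class.

A class is \emph{closed} if it contains some tuple together with its cyclic shift by $rs$ positions. It \emph{represents} a family of multisets if it contains an ordering of each member. Note that every flexible component is represented by a closed class.

\begin{fact}\label{fact:walks}
Every pattern on $[m]$ has the following properties.
\begin{enumerate}
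\item\label{it:walk} Let $x$ and $y$ lie in a closed class and let $t\ge2km^k$ be a multiple of $k$. Then there are walks from $x$ to $y$ with $t$ steps and with $t+r$ steps.
\item\label{it:perm} If $s\nmid k$, then every class is invariant under permutations of the positions. In particular, every class is closed.
\end{enumerate}
\end{fact}

\begin{proof}
Suppose $x$ and $y$ have the same colour and differ only in the block $\{js+1,\dots,js+s\}$. Reading the indices of $x$ and $y$ modulo $k$, put $z_p=x_p$ for $1\le p\le k+js$ and $z_p=y_p$ for $k+js<p\le k+ks$. The first $j+1$ windows are orderings of the multiset of $x$, and the others are orderings of that of $y$. So every move, including the trivial one, gives a walk with $k$ steps.

Repeating a tuple periodically gives a walk with $r$ steps to its shift by $rs$ positions. Any two tuples in a class are fewer than $m^k$ moves apart. Concatenating these walks and padding with trivial moves proves~\ref{it:walk}.

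If $s\nmid k$, then $\gcd(k,s)<s$, and a block starts at every position congruent to $1$ modulo $\gcd(k,s)$. Hence any two consecutive positions share a block, and exchanging their entries is a move. This proves~\ref{it:perm}.
\end{proof}

\begin{lemma}[Pattern Lemma]\label{lem:pattern}
For $\eta>0$ and sufficiently large $m$, every pattern on $[m]$ has a closed class $\cW$ such that every weighting $w$ that covers all injective tuples in $\cW$ satisfies $\overline w\ge\frac1{1+\lambda}-\eta$.
\end{lemma}

\begin{proof}
We may assume $\eta<\frac1{k(k+1)}$. Let $\cC$ be given by Lemma~\ref{lem:centre}. Since $\lambda\ge\tau$, we are done if a closed class represents $\cC$. This is the case if $\cC$ is flexible, and by Fact~\ref{fact:walks}\ref{it:perm} also if $s\nmid k$. So let $s\mid k$, which means $\tau=1/k$, and let $\cC=\Lambda_j(X)$ with $0<j<k$. Put $Y=[m]\setminus X$ and $\xi=|X|/m$.

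The weightings $\frac kj\mathbf 1_X$ and $\frac k{k-j}\mathbf 1_Y$ both cover all $k$-sets in $\cC$, so neither is small. This gives
\begin{equation}\label{eq:xi}
\frac{j-1}k<\frac j{k+1}-\eta<\xi<\frac{j+1}{k+1}+\eta<\frac{j+1}k,
\end{equation}
and in particular $|X|,|Y|\ge k$. Let $w_X$ and $w_Y$ denote the means of a weighting $w$ on $X$ and on $Y$, so that $\overline w=\xi w_X+(1-\xi)w_Y$. If $w$ covers all $k$-sets in $\Lambda_i$, then averaging over these sets yields
\begin{equation}\label{eq:avg}
\frac ik\,w_X+\Big(1-\frac ik\Big)w_Y\ge1.
\end{equation}

\smallskip\noindent\emph{Case 1: $s=1$.}
Let $d=\gcd(k,r)$. Call $i$ \emph{usable} if $\Lambda_i$ is monochromatic and, in addition, its component is flexible or $k/d$ divides $i$. For usable $i$ a closed class represents $\Lambda_i$. This is clear if the component is flexible. Otherwise let $I\subseteq[k]$ be a union of residue classes modulo $d$ with $|I|=i$. The tuples with entries from $X$ exactly in the positions of $I$ all lie in one class. This set of tuples is invariant under the shift by $r$ positions, so the class is closed.

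We may thus assume that $j$ is not usable. If $\Lambda_i$ is monochromatic and $i$ is not usable, then $\Lambda_{i-1}$ and $\Lambda_{i+1}$ are monochromatic by Fact~\ref{fact:basic}\ref{it:layer} and~\ref{it:next}. Moving away from $j$ in either direction, we therefore reach a usable index no later than at the next multiple of $k/d$. So there are usable indices $i<j<i'$ with $i'-i\le k/d$, and $i/k<\xi<i'/k$ by~\eqref{eq:xi}.

By~\eqref{eq:avg}, a weighting covering all $k$-sets in $\Lambda_i$ has mean at least $\frac{1-\xi}{1-i/k}$. One covering all $k$-sets in $\Lambda_{i'}$ has mean at least $\frac{\xi}{i'/k}$. The larger of these two fractions is at least
\[
\frac{(1-\xi)+\xi}{(1-i/k)+i'/k}\ge\frac1{1+1/d}=\frac1{1+\lambda}.
\]
So one of the two corresponding closed classes is as required.

\smallskip\noindent\emph{Case 2: $s\ge2$.}
Here the blocks partition $[k]$ into $q\ge2$ intervals. Exchanging $X$ and $Y$ if necessary, we may assume $j\le k/2$. It suffices to find a closed class representing either $\Lambda_j$ or $\Lambda_{j-1}\cup\Lambda_{j+1}$. Indeed, by~\eqref{eq:xi} a convex combination of the inequalities~\eqref{eq:avg} for $i=j\pm1$ reads $\overline w\ge1$. The layers $\Lambda_{j-1}$ and $\Lambda_{j+1}$ have the same colour by Fact~\ref{fact:basic}\ref{it:next}.

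Suppose that $i\ge0$ is even, that $i+2\le k/2+1$, and that $\Lambda_i\cup\Lambda_{i+2}$ is monochromatic. We show that a closed class represents $\Lambda_i\cup\Lambda_{i+2}$. Consider the tuples in these two layers that have an even number of entries from $X$ in every block. Every member of the two layers has such an ordering, because $k/2+1\le2q\lfloor s/2\rfloor$.

These tuples lie in a single class. Tuples with the same numbers of entries from $X$ in all blocks are joined by moves, and every such tuple in $\Lambda_{i+2}$ is one move away from one in $\Lambda_i$. Within $\Lambda_i$ we can transfer two entries from $X$ between blocks, by first raising the number in one block and then lowering it in the other. Finally, the set of these tuples is invariant under the shift by $s$ positions, so its class is closed.

If $j$ is odd, apply this with $i=j-1$. If $j$ is even and $\Lambda_{j-1}$ is a component, then $\Lambda_{j-2}$ has the colour of $\Lambda_j$, and we take $i=j-2$. In the remaining case $\Lambda_{j-1}$ lies in a flexible component, so one closed class contains all orderings of its members. Every member of $\Lambda_{j+1}$ has an ordering with two entries from $X$ in the first block, and replacing both by elements of $Y$ is a move. Hence this class represents $\Lambda_{j+1}$ as well.
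\end{proof}

\subsection{Connecting}

Throughout this subsection $V$ is a set of $N$ vertices whose $k$-subsets are coloured red and blue. We first show that many $m$-tuples of vertices extend robustly to a blown-up pattern.

Let $S=(v_1,\dots,v_m)\in V^m$ be injective and let $b\ge k$. A \emph{$b$-extension} of $S$ with a given pattern consists of disjoint $b$-sets $U_1,\dots,U_m\subseteq V\setminus S$ with the following property. Give the index $i$ to all vertices of $U_i\cup\{v_i\}$. Then a $k$-set has the colour that the pattern assigns to its multiset of indices whenever
\begin{itemize}
\item it lies in $U_1\cup\dots\cup U_m$, or
\item it lies in $U_1\cup\dots\cup U_m\cup S$ and its indices are distinct.
\end{itemize}
We call $S$ \emph{$(b,\eps)$-robust} for the pattern if every set of at most $\eps N$ vertices is disjoint from $U_1\cup\dots\cup U_m$ for some such extension.

\begin{lemma}\label{lem:robust}
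For all $m,b\ge k$ there is an $\eps>0$ such that, for sufficiently large $N$, at least $N^m/2$ tuples in $V^m$ are $(b,\eps)$-robust for some pattern.
\end{lemma}

\begin{proof}
By the product Ramsey theorem (see~\cite{GRS}) there is a $b'$ with the following property. Any $m$ disjoint $b'$-sets in $V$ have $b$-subsets on whose union the colour of a $k$-set depends only on the sizes of its intersections with them.

The \emph{type} of an injective $m$-tuple is the colouring it induces on the $k$-subsets of $[m]$. There are at most $K=2^{m^k}$ types and at most $K$ patterns. A \emph{box} consists of $m$ sequences of $b'+1$ vertices each, with all $m(b'+1)$ vertices distinct. Its \emph{transversals} are the $m$-tuples taking one vertex from each sequence, and its \emph{root} is the transversal of first entries. By supersaturation~\cite{Er,ES} there is a $\zeta>0$ such that, for large $N$, any set of at least $N^m/(4K)$ tuples contains all transversals of at least $\zeta N^{m(b'+1)}$ boxes. Put $\eps'=\zeta/(2mb')$.

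Call an injective tuple $S$ \emph{fragile} if some set of at most $\eps'N$ vertices contains a non-root vertex of every box that has root $S$ and whose transversals all have the type of $S$. Suppose there are $N^m/4$ fragile tuples. Then $N^m/(4K)$ of them share a type, and one of these is the root of at least $\zeta N^{mb'}$ boxes whose transversals all have that type. But at most $mb'\eps'N^{mb'}<\zeta N^{mb'}$ boxes with this root have a non-root vertex in a given set of at most $\eps'N$ vertices, a contradiction.

So at least $N^m/2$ tuples $S$ are injective and not fragile. For such an $S$, the choice of $b'$ shows that every set of at most $\eps'N$ vertices is avoided by a $b$-extension with some pattern. Then $S$ is $(b,\eps'/K)$-robust for some pattern. Otherwise each pattern would have a set of at most $\eps'N/K$ vertices meeting all its extensions, and the union of these sets would meet every extension.
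\end{proof}

Fix a colour. For disjoint injective tuples $x,y\in V^k$ we say that $x$ is \emph{$(t,\eps)$-linked} to $y$ if, for every set $Z$ of at most $\eps N$ vertices, there is an $\ell$-path of this colour from $x$ to $y$ with $t$ steps and no inner vertex in $Z$. A set of injective $k$-tuples is \emph{admissible} if $s\mid k$ or if it is invariant under permutations of the positions.

\begin{lemma}[Connecting Lemma]\label{lem:connecting}
For every $\eta>0$ there are $\delta,\eps>0$ and a positive multiple $t$ of $P$ such that, for sufficiently large $N$, there are a colour and an admissible set $\cE\subseteq V^k$ of tuples of this colour with the following properties.
\begin{enumerate}
\item\label{it:c1} For all disjoint $x,y\in\cE$, the tuple $x$ is $(t,\eps)$-linked and $(t+r,\eps)$-linked to $y$.
\item\label{it:c2} Every weighting $w$ of $V$ that covers all but at most $\delta N^k$ tuples in $\cE$ satisfies $\overline w\ge\frac1{1+\lambda}-3\eta$.
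\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\eta<1/2$. Choose $m$ so large that Lemma~\ref{lem:pattern} applies, that $k/\tau\le\eta m$, and that $\exp(-2\eta^2\tau^2m)<p/2$, where $p=1/(8m^k)$. Let $t_0\ge2km^k+2k$ be a multiple of $P$, put $b=k+(t_0+P)s$, and let $\eps_0$ be given by Lemma~\ref{lem:robust}. Set
\[
t=4t_0,\qquad\delta=\frac p{4m^k},\qquad\theta=\frac{p\delta^2}3,\qquad\eps=\min\Big\{\frac{\eps_0}2,\frac\theta{4k}\Big\}.
\]
For $S=(v_1,\dots,v_m)$ and $x\in[m]^k$ write $S_x=(v_{x_1},\dots,v_{x_k})$.

For every $(b,\eps_0)$-robust $S$ fix a pattern witnessing this and a class $\cW(S)$ as in Lemma~\ref{lem:pattern}. The class contains an injective tuple, since otherwise the zero weighting would contradict that lemma. By the pigeonhole principle there are a colour, say red, and an injective tuple $\iota\in[m]^k$ such that for at least $2pN^m$ robust tuples $S$ the class $\cW(S)$ is red and contains $\iota$. Call these tuples $S$ \emph{special}. Let $A$ be the set of those $a\in V^k$ for which at least $pN^{m-k}$ special tuples satisfy $S_\iota=a$. Then $|A|\ge pN^k$.

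For $a\in A$ let $\cE_a$ be the set of injective tuples $x$ disjoint from $a$ such that, in red, $x$ is $(t_0,\eps_0)$-linked and $(t_0+r,\eps_0)$-linked to $a$, and $a$ is $(t_0,\eps_0)$-linked to $x$. We claim the following.
\begin{equation}\label{eq:Ea}
\parbox{0.8\textwidth}{If $S$ is special, $S_\iota=a$, and $x\in\cW(S)$ is injective and disjoint from $\iota$, then $S_x\in\cE_a$.}
\end{equation}
Fact~\ref{fact:walks}\ref{it:walk} provides walks in the pattern between $x$ and $\iota$, in either direction, with $t_0-2k$ and with $t_0-2k+r$ steps. Prolong such a walk at both ends by $k$ steps that repeat the end window periodically. Given $Z$, take a $b$-extension of $S$ avoiding $Z$. Replace the first and the last $k$ terms of the walk by the corresponding vertices of $S$, and all other terms by distinct vertices from the corresponding sets $U_i$. A window containing a vertex of $S$ lies in one of the periodic end pieces, so its indices are distinct. Hence all windows are red, and~\eqref{eq:Ea} follows.

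We select $a$ by dependent random choice (see~\cite{FoS}). Call a pair $(x,y)$ of $k$-tuples \emph{weak} if fewer than $\theta N^k$ tuples $a\in A$ satisfy $x,y\in\cE_a$. By double counting, we can fix an $a\in A$ such that $\cE_a\times\cE_a$ contains at most $\theta N^{2k}/p$ weak pairs. If $|\cE_a|<\delta N^k$, put $\cE'=\emptyset$. Otherwise let $\cE'$ consist of those $x\in\cE_a$ that form a weak pair with at most $\delta N^k/3$ members of $\cE_a$. In both cases $|\cE_a\setminus\cE'|\le\delta N^k$. Let $\cE=\cE'$ if $s\mid k$. If $s\nmid k$, let $\cE$ be the set of tuples all of whose reorderings lie in $\cE'$. Then $\cE$ is red and admissible.

To verify~\ref{it:c1}, let $x,y\in\cE$ be disjoint and let $|Z|\le\eps N$. At least $\delta N^k/3$ tuples $z\in\cE_a$ form a weak pair with neither $x$ nor $y$. Fewer than $\theta N^k$ tuples meet any given set of at most $2\eps N$ vertices. So we can successively choose such a $z$ and then $a_1,a_2\in A$ with $x,z\in\cE_{a_1}$ and $z,y\in\cE_{a_2}$, where $z$, $a_1$, and $a_2$ avoid $Z$, $x$, $y$, and each other.

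Now choose red $\ell$-paths from $x$ to $a_1$, from $a_1$ to $z$, from $z$ to $a_2$, and from $a_2$ to $y$, each with its inner vertices outside $Z$ and outside everything chosen before. The first can be given $t_0$ or $t_0+r$ steps and the others $t_0$ steps. Their concatenation is the required path.

To verify~\ref{it:c2}, let $w$ be as stated there. Call a tuple \emph{exceptional} if it lies in $\cE_a\setminus\cE'$ or is an uncovered member of $\cE$. There are at most $2\delta N^k$ exceptional tuples. Choose $S$ at random with $S_\iota=a$ and with the other entries independent and uniform in $V$. Then $S$ is special with probability at least $p$.

The probability that $S_x$ is exceptional for some injective $x$ disjoint from $\iota$ is at most $2\delta m^k=p/2$. By Hoeffding's inequality, the probability that $\sum_{i\notin\iota}w(v_i)>(\overline w+\eta)m$ is at most $\exp(-2\eta^2\tau^2m)<p/2$. Fix a special $S$ for which neither event occurs.

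Define a weighting of $[m]$ by $w'(i)=1/\tau$ for $i\in\iota$ and $w'(i)=w(v_i)$ otherwise. It covers every injective tuple meeting $\iota$. If $x\in\cW(S)$ is injective and disjoint from $\iota$, then $S_x\in\cE'$ by~\eqref{eq:Ea} and the choice of $S$. When $s\nmid k$, the same holds for all reorderings of $x$ by Fact~\ref{fact:walks}\ref{it:perm}. Hence $S_x\in\cE$, and $S_x$ is covered by $w$ because it is not exceptional. So $w'$ covers all injective tuples in $\cW(S)$, and Lemma~\ref{lem:pattern} gives
\[
\frac1{1+\lambda}-\eta\le\overline{w'}\le\overline w+\eta+\frac k{\tau m}\le\overline w+2\eta.\qedhere
\]
\end{proof}

\begin{lemma}[Reservoir Lemma]\label{lem:reservoir}
Let $0<\rho\le1$, let $\cE$, $t$, and $\eps$ be as in Lemma~\ref{lem:connecting}, and let $N$ be sufficiently large. Then there is a set $W\subseteq V$ with $|W|\le\rho N$ such that the following holds. For all disjoint $x,y\in\cE$ and $t'\in\{t,t+r\}$ there are at least $\sqrt N$ paths of the colour of $\cE$ from $x$ to $y$ with $t'$ steps whose sets of inner vertices are pairwise disjoint subsets of $W$.
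\end{lemma}

\begin{proof}
Put $K=k+(t+P)s$. By Lemma~\ref{lem:connecting}\ref{it:c1}, for given $x$, $y$, and $t'$ we can greedily find $\eps N/K$ such paths with pairwise disjoint sets of inner vertices. Put every vertex into $W$ independently with probability $\rho/2$. Each of these sets then lies in $W$ with probability at least $(\rho/2)^K$, independently of the others. The lemma follows from Chernoff's inequality and a union bound over the at most $2N^{2k}$ choices of $(x,y,t')$.
\end{proof}

\subsection{Path-Tiling}

Let $V_1,\dots,V_k$ be disjoint vertex sets in a $k$-uniform hypergraph. Their \emph{density} is the number of edges with one vertex in each of them, divided by $|V_1|\cdots|V_k|$. They are \emph{$\eps$-regular} if this density changes by at most $\eps$ whenever each $V_i$ is replaced by a subset of size at least $\eps|V_i|$. We use the weak regularity lemma in the following form (see~\cite{Ch,FR}).

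\begin{lemma}\label{lem:reg}
For every $\eps>0$ there is a $T_1$ such that every sufficiently large $k$-uniform hypergraph on $N$ vertices has a vertex partition $V_0,V_1,\dots,V_T$ with $1/\eps\le T\le T_1$, $|V_0|\le\eps N$, and $|V_1|=\dots=|V_T|$, in which all but at most $\eps\binom Tk$ of the $k$-subsets of $\{V_1,\dots,V_T\}$ are $\eps$-regular.\qed
\end{lemma}

Our tile is the following homomorphism from a long $\ell$-path onto the single edge $[k]$. Let $h=k-(q-1)s\in[s]$. Map the first window to $(1,\dots,k)$. In every step, give the $s$ new vertices the images of the $s$ vertices that leave the window, in the same order, except that the $h$-th and the $s$-th image are interchanged.

Every window is then mapped bijectively onto $[k]$. The image of the window changes by the same permutation of positions in each step, so it is $(1,\dots,k)$ again after every multiple of $P$ steps. Let $c_i$ be the proportion of the $Ps$ new vertices in one period that are mapped to $i$. The image $k$ passes through the positions $k,k-s,\dots,h$ and then returns to position $k$, so it is given to one new vertex every $q$ steps. If $s\mid k$, then $h=s$ and the same is true for all images. Thus
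\begin{equation}\label{eq:loads}
c_1+\dots+c_k=1,\qquad c_k=\tau,\qquad\text{and}\qquad c_1=\dots=c_k=1/k\ \text{ if }s\mid k.
\end{equation}

Given a set $\cE$ of injective $k$-tuples, an \emph{$\cE$-path} is an $\ell$-path whose number of steps is a positive multiple of $P$, all of whose windows are reorderings of members of $\cE$, and whose windows after $0,P,2P,\dots$ steps belong to $\cE$.

\begin{lemma}[Path-Tiling Lemma]\label{lem:tiling}
For all $\alpha,\delta>0$ there is a $Q$ such that the following holds for all $\beta\in(0,1]$ and all sufficiently large $N$. Let $|V|=N$ and let $\cE\subseteq V^k$ be admissible. Then there are at most $Q$ disjoint $\cE$-paths with at least $(\beta-\alpha)N$ vertices in total, or there is a weighting $w$ of $V$ with $\overline w\le\beta$ that covers all but at most $\delta N^k$ tuples in $\cE$.
\end{lemma}

\begin{proof}
Let $\eps=\min\{\alpha/4,\ \delta/(k^2+k+3),\ 1/4\}$ and let $\cH$ be the hypergraph of the sets underlying the tuples in $\cE$. Apply Lemma~\ref{lem:reg} to $\cH$ and put $M=|V_1|$. The reduced hypergraph $\cR$ on $[T]$ has as edges the $k$-sets that index $\eps$-regular tuples of density at least $2\eps$. Consider weights $f(y)\ge0$ on the orderings $y=(y_1,\dots,y_k)$ of the edges of $\cR$ such that
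\begin{equation}\label{eq:lp}
\sum_{i=1}^k\ \sum_{y\colon y_i=v}c_if(y)\le1\qquad\text{for every }v\in[T].
\end{equation}

Suppose first that $\sum_yf(y)<\beta T$ for all such $f$. By linear programming duality there is a function $u\colon[T]\to[0,\infty)$ with sum less than $\beta T$ such that $\sum_ic_iu(y_i)\ge1$ for all $y$. Averaging over the orderings of an edge $e$ with a given last vertex and using~\eqref{eq:loads}, we get $\|e\|_u\ge1$. This remains true when $u$ is truncated at $1/\tau$.

Let $w$ equal $\min\{u(v),1/\tau\}$ on $V_v$ and $0$ on $V_0$. Then $\overline w\le\beta$. An uncovered tuple of $\cE$ meets $V_0$, or has two vertices in one cluster, or lies across clusters that are irregular or have density less than $2\eps$. So there are at most $(k+k^2+1+2)\eps N^k\le\delta N^k$ such tuples.

Now suppose that some $f$ satisfies~\eqref{eq:lp} and $\sum_yf(y)\ge\beta T$. Put $\zeta=\eps^2/(k\cdot k!\cdot T^k)$ and let $K$ be the largest integer of the form $k+jPs$ that is at most $\zeta M$. For every $y$ we shall embed $\lfloor(1-2\eps)f(y)M/K\rfloor$ disjoint $\cE$-paths with $K$ vertices, each of which uses at most $1+c_iK$ vertices of $V_{y_i}$ for all $i\in[k]$. The number of paths is at most $N/K$, which is bounded by a constant $Q$ depending only on $k$ and $\eps$. Together they have at least
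\[
(1-2\eps)\beta TM-T^kK\ge(\beta-4\eps)N\ge(\beta-\alpha)N
\]
vertices. By~\eqref{eq:lp}, at any time every cluster has at least $2\eps M-Q\ge\lceil\eps M\rceil$ unused vertices.

To embed one path for $y$, take sets $U_i\subseteq V_{y_i}$ of $M'=\lceil\eps M\rceil$ unused vertices. By regularity, at least $\eps(M')^k$ edges of $\cH$ have one vertex in each $U_i$. If $s\nmid k$, then all of them, ordered accordingly, lie in $\cE\cap(U_1\times\dots\times U_k)$. If $s\mid k$, then after renumbering the sets $U_i$ at least $\eps(M')^k/k!$ of them do. The renumbering is harmless, since in this case all $c_i$ are equal.

From these edges repeatedly delete all edges through a $(k-1)$-set that lies in fewer than $\eps M'/(k\cdot k!)$ of the remaining ones. Only $k(M')^{k-1}$ sets are concerned, so a non-empty family survives. In it, every $(k-1)$-subset of an edge lies in at least $\eps M'/(k\cdot k!)\ge K$ edges.

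Start from any surviving edge. In each step exchange the $s$ vertices leaving the window, one at a time, for new vertices from the same sets $U_i$, always keeping a surviving edge. Append the new vertices in the order prescribed by the homomorphism above. This can be continued until the path has $K$ vertices, and the result is an $\cE$-path with $1+c_i(K-k)$ vertices in $U_i$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}

We find the well-connected set $\cE$, set aside a reservoir, tile the remaining vertices with $\cE$-paths, and join the paths after adjusting their total length.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
There are only $P$ possible residues $r$ of $n/s$ modulo $P$, so we may treat each of them separately. If $s=1$, then $\gcd(k,n)=\gcd(k,r)$. Hence $\lambda$ has the same meaning in Theorem~\ref{thm:upper} as in the lemmas.

Put $\eta=\gamma/40$. Let $\delta$, $\eps$, and $t$ be given by Lemma~\ref{lem:connecting}, and let $Q$ be given by Lemma~\ref{lem:tiling} for $\alpha=\eta$ and $\delta$. Let $n$ be sufficiently large, and consider a red--blue colouring of the $k$-subsets of a set $V$ of size $N=\lceil(1+\lambda+\gamma)n\rceil$. Lemma~\ref{lem:connecting} provides a set $\cE$, which we may assume to be red. Let $W$ be given by Lemma~\ref{lem:reservoir} for $\rho=\eta\tau$, and let $\cE^*$ be the admissible set of those tuples in $\cE$ that avoid $W$.

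Apply Lemma~\ref{lem:tiling} to $\cE^*$ with $\beta=\frac1{1+\lambda}-5\eta$. Suppose it returns a weighting $w$. Raising $w$ to $1/\tau$ on $W$ increases the mean by at most $\eta$, and the new weighting covers all but at most $\delta N^k$ tuples in $\cE$. This contradicts Lemma~\ref{lem:connecting}\ref{it:c2}. Hence there are $Q'\le Q$ disjoint red $\cE^*$-paths in $V\setminus W$ with at least
\[
\Big(\frac1{1+\lambda}-6\eta\Big)N\ge\Big(1+\frac\gamma2-18\eta\Big)n\ge n+kQ
\]
vertices in total. In particular, they have at least $n/s$ steps in total.

The number $n/s-Q't-r$ is a multiple of $P$, and it is at least $Q'P$ because $n$ is large. Removing the last $P$ steps from an $\cE^*$-path with more than $P$ steps leaves an $\cE^*$-path. We may therefore shorten the paths until they have exactly $n/s-Q't-r$ steps in total. Their first and last windows are $2Q'$ pairwise disjoint members of $\cE$.

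Arrange the paths cyclically and join the last window of each to the first window of the next by a red $\ell$-path whose inner vertices lie in $W$. One of these connections is given $t+r$ steps and all others $t$ steps. Only boundedly many vertices of $W$ are used, so by Lemma~\ref{lem:reservoir} the connections can be chosen one after another with disjoint sets of inner vertices. The result is a red $\ell$-cycle with exactly $n/s$ edges, that is, a red copy of $C_n^{k,\ell}$.
\end{proof}

\end{document}
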